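\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Cut}{\mathsf C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Bounded representatives on arbitrary open sets]
{Exact Truncation and Bounded Representatives on Arbitrary Open Sets}
\author{Claude}
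\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v$ be an $\ell$-form on $\R^n$, $1\le\ell\le n-1$, with coefficients in
$\dot W^{n/p,p}$, $1<p<\infty$. For each $\lambda\ge0$ we construct a form $u$
with $\norm u_{\dot W^{n/p,p}}\lesssim\norm v_{\dot W^{n/p,p}}$ such that
\[
 du=dv,\qquad u=v\ \text{ on }\{|v|\le\lambda\},\qquad
 |u|\le\lambda+C\norm v_{\dot W^{n/p,p}}.
\]
The construction shows that the Bourgain--Brezis theorem holds with Dirichlet
boundary conditions on every open set, with a constant independent of the set.
We determine all homogeneous constant-coefficient operators that can replace
$d$, assuming neither ellipticity nor constant rank. The proof is a local
iteration which corrects the error where an auxiliary measure concentrates
and, near each point where $v$ is small, erases its own corrections in finitely
many steps. Duality gives endpoint $L^1$ estimates on arbitrary open sets and
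a circulation inequality for surfaces with boundary.
\end{abstract}

\maketitle

\section{Introduction}

For $1<p<\infty$ the space $\dot W^{n/p,p}(\R^n)$ contains unbounded functions.
Bourgain and Brezis found that the unbounded part of an $\ell$-form in
$\dot W^{1,n}$, $1\le\ell\le n-1$, can always be taken to be closed
\cite{BB03,BB07}, and they asked for the same statement at every critical
exponent \cite[Open Problem~2]{BB07}. The range $p>n-\ell$ was settled in
\cite{BMR13,BRWY19}. Ars\'enio \cite{Ar26a} reached a sequence of exponents
tending to $1$, and Dai, Deng, Shi, Wu and Yang \cite{DDSWY26} obtained all
$1<p<\infty$. An independent treatment of $p\le2$, including ranges of Besov
and Triebel--Lizorkin spaces, is in \cite{Ar26b}. These are results on the
whole space. With Dirichlet conditions, bounded solutions were obtained for
$p=n$ on Lipschitz domains for the divergence \cite{BB03} and on cubes for
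Hodge systems \cite{BB07}; see also \cite{BVS07} for smooth domains. There the
constants depend on the domain.

We show that the domain plays no role. The reason is that a form can be made
bounded, with its exterior derivative unchanged, by modifying it only where it
is large. In the statement, elements of $\dot W^{n/p,p}$ are functions rather
than classes modulo constants. The spaces $\dot W^{n/p,p}_0(\Omega)$ and
$C_0(\Omega)$ are the closures of $C_c^\infty(\Omega)$ in $\dot W^{n/p,p}$ and
in $L^\infty$; see Section~\ref{sec:notation}.

\begin{theorem}[Truncation modulo closed forms]\label{thm:main}
For $1\le\ell\le n-1$ and $1<p<\infty$ there is $C=C(n,\ell,p)$ with the
following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item For every $v\in\dot W^{n/p,p}(\R^n;\Lambda^\ell)$ and $\lambda\ge0$
there is $u\in\dot W^{n/p,p}(\R^n;\Lambda^\ell)$ such that
\begin{equation}\label{eq:main-a}
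\begin{gathered}
 du=dv,\qquad u=v\quad\text{a.e. on }\{|v|\le\lambda\},\\
 \norm u_{L^\infty}\le\lambda+C\norm v_{\dot W^{n/p,p}},\qquad
 \norm u_{\dot W^{n/p,p}}\le C\norm v_{\dot W^{n/p,p}}.
\end{gathered}
\end{equation}
\item For every open set $\Omega\subset\R^n$ and every
$v\in\dot W^{n/p,p}_0(\Omega;\Lambda^\ell)$ there is
$u\in(\dot W^{n/p,p}_0\cap C_0)(\Omega;\Lambda^\ell)$ such that
\begin{equation}\label{eq:main-b}
 du=dv,\qquad
 \norm u_{L^\infty}+\norm u_{\dot W^{n/p,p}}\le C\norm v_{\dot W^{n/p,p}}.
\end{equation}
\end{enumerate}
\end{theorem}

Taking $\lambda=0$ in (a) and discarding the coincidence set recovers the
theorem of \cite{DDSWY26}, which is not used here. Part (b) is not accessible
by the usual Whitney localization of that theorem. Such a localization needs a
Hardy inequality, and the critical Hardy inequality fails already on a
punctured ball. Part (a) also differs from the $L^\infty$ and Lipschitz
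truncations of closed fields in \cite{BDS13,Sc22}. Those change the field on a
superlevel set of a maximal function, which may contain points where the field
vanishes.

The same holds for general systems. Let
$L=\sum_{|\alpha|=m}L_\alpha\partial^\alpha$, $m\ge1$, be a nonzero operator
with constant coefficients $L_\alpha:V\to W$. Write
$L(\xi)=\sum L_\alpha\xi^\alpha$, and let $\cO_L\subset\R^n$ be the open set of
full measure on which $L(\xi)$ has maximal rank. The relevant condition is
\begin{equation}\label{eq:span}
 \operatorname{span}\bigcup_{\xi\in\cO_L}\ker L(\xi)=V.
\end{equation}
If $L$ has constant rank, it says that the adjoint $L^*$ is canceling in the
sense of Van Schaftingen \cite{VS13}. It holds for $d$ on $\ell$-forms, where
$\ker L(\xi)=\xi\wedge\Lambda^{\ell-1}$.

\begin{theorem}[Truncation for homogeneous systems]\label{thm:general}
Assume \eqref{eq:span}. Let $v\in C_c^\infty(\R^n;V)$, and let $\cK\subset V$
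be a closed convex set containing $0$. There is $u\in C_c^\infty(\R^n;V)$ with
\begin{equation}\label{eq:general-support}
 Lu=Lv,\qquad \supp(u-v)\subset\{x:v(x)\notin\cK\},
\end{equation}
for which the estimates
\begin{equation}\label{eq:general-bounds}
 \sup_{x}\dist(u(x),\cK)\le C(L,Z)\norm v_Z,\qquad
 \norm u_X\le C(L,X)\norm v_X
\end{equation}
hold simultaneously for all of the following norms:
\begin{itemize}[leftmargin=1.6em]
\item $\norm v_Z$ is $\norm{|D|^{n/p}v}_{L^p}$, or
$\norm v_{\dot F^{n/p}_{p,q}}$ with $1\le q\le\infty$, or
$\norm v_{\dot B^{n/p}_{p,q}}$ with $1\le q<\infty$, where $1\le p<\infty$;
\item $X$ is $\dot B^s_{p,q}$ or $\dot F^s_{p,q}$ with $s>0$ and
$1\le p,q\le\infty$, where $p<\infty$ in the second case.
\end{itemize}
Moreover, Theorem~\ref{thm:main} holds with $L$ in place of $d$ and
$C=C(L,p)$. Conversely, if the conclusion of
Theorem~\ref{thm:main}\textup{(b)} holds for $L$ on one nonempty bounded open
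set and for one $p\in(1,\infty)$, then $L$ satisfies \eqref{eq:span}.
\end{theorem}

We make no claim for $Z=\dot B^{n/p}_{p,\infty}$, nor for Sobolev spaces on
$\Omega$ without boundary conditions.

The argument has three parts. First, Section~\ref{sec:reduction} reduces every
operator to one problem: approximate a Lipschitz function of $v$, up to a
bounded error, by a higher gradient $\nabla^k\phi$ with prescribed zeros.
Second, Section~\ref{sec:scales} attaches a finite measure $\mu$ to $v$ and
calls a scale heavy at $x$ if
\[
 \mu(B(x,r/16))>\tfrac12\mu(B(x,r)).
\]
At each scale the heavy points form small, well-separated clusters. At the
other scales the mass is at least halved, so the Littlewood--Paley pieces of
$v$ are summable over them, uniformly in $x$. Third,
Section~\ref{sec:iteration} builds $\phi$ from coarse to fine scales, removing
a fraction of the accumulated error on each cluster. The amount removed is
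comparable to the local Littlewood--Paley piece of $v$, which preserves
regularity. When the low-frequency parts of $v$ descend from a large value to
a small one, these amounts add up to more than the whole error, which must
therefore become exactly zero. Section~\ref{sec:closure} passes to nonsmooth
data. Sections~\ref{sec:duality} and~\ref{sec:consequences} give the dual
estimates and two applications.

The dichotomy between heavy and light scales is related to Stolyarov's chains
of cubes of maximal mass \cite{St24}, on which \cite{DDSWY26} relies, and to
the heavy path decomposition of \cite{ST83}. Cutting off a potential after
subtracting a polynomial is standard in truncation theory. For the endpoint
$L^1$ theory on $\R^n$, see \cite{St22,St26,VS13,VS14}. Our reference for
function spaces is \cite{Tr83}.

\section{Notation and critical spaces}\label{sec:notation}

Target spaces are real, finite-dimensional and Euclidean. Balls are closed,
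and $\frac12B$ is the concentric ball of half the radius. Put
\[
 \norm v_{Y_p}=\norm{|D|^{n/p}v}_{L^p},\qquad 1\le p<\infty.
\]
For $p=1$ this is used only on test functions. For $p>1$ the space
$\dot W^{n/p,p}=\dot F^{n/p}_{p,2}$ embeds in $\mathrm{BMO}$, and we realize it
as the space $Y_p$ of $\mathrm{BMO}$ functions with $\norm v_{Y_p}<\infty$.
The seminorm vanishes exactly on constants. Closures are taken in the complete
norm $\norm v_{Y_p}+\int_{B(0,1)}|v|$, and convergence in this norm implies
convergence in $L^1_{\rm loc}$. If $\Omega$ is bounded, then
$\dot W^{1,n}_0(\Omega)$ is the usual space $W^{1,n}_0(\Omega)$.

\begin{lemma}[Critical cutoffs]\label{lem:capacity}
Let $1<p<\infty$. There are functions $g\in C_c^\infty(\R^n;[0,1])$, equal to
$1$ near the origin, with $\norm g_{Y_p}$ arbitrarily small. Moreover,
$C_c^\infty(\R^n)$ is dense in $Y_p$.
\end{lemma}

\begin{proof}
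Fix $g_1\in C_c^\infty(\R^n;[0,1])$ equal to $1$ near $0$. The functions
$|D|^{n/p}[g_1(\cdot/R)]=R^{-n/p}(|D|^{n/p}g_1)(\cdot/R)$ tend weakly to zero
in $L^p$ as $R\to\infty$. Mazur's lemma gives the first claim. The seminorm is
dilation invariant, so we may arrange that $g=1$ on $B(0,1)$. Hence constants
lie in the closure of $C_c^\infty$. Density modulo constants is standard.
\end{proof}

Set $r_j=16^{-j}$, $j\in\mathbb Z$. Fix a real radial
$\varphi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. For
$v\in C_c^\infty(\R^n;V)$ write
\begin{equation}\label{eq:LP}
\begin{gathered}
 v_j=\varphi(r_jD)v,\qquad \Delta_jv=v_{j+1}-v_j,\\
 h_j=|\Delta_jv|,\qquad h_j^*(x)=\sup_{B(x,13r_{j+1})}h_j.
\end{gathered}
\end{equation}
Then $v_j\to0$ uniformly as $j\to-\infty$. As $j\to+\infty$, we have $v_j\to v$
uniformly and $\norm{h_j}_{L^\infty}=O(r_j^N)$ for every $N$. The norms of $v$
in $\dot B^s_{p,q}$ and $\dot F^s_{p,q}$ are equivalent to those of
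$(r_j^{-s}h_j)_j$ in $\ell^q(L^p)$ and $L^p(\ell^q)$, respectively.

Let $\cM$ be the Hardy--Littlewood maximal operator and
$\cM_\theta g=(\cM|g|^\theta)^{1/\theta}$, $0<\theta<1$. By the
Hardy--Littlewood and Fefferman--Stein inequalities, $\cM_\theta$ is bounded on
$\ell^q(L^p)$ for $1\le p,q\le\infty$, and on $L^p(\ell^q)$ if also $p<\infty$.
Peetre's inequality for band-limited functions \cite[Section~1.3.1]{Tr83} gives
\begin{equation}\label{eq:peetre}
 h_j^*(y)\lesssim\Bigl(1+\frac{|x-y|}{r_j}\Bigr)^{n/\theta}\cM_\theta h_j(x),
 \qquad x,y\in\R^n.
\end{equation}

\section{Reduction to higher gradients}\label{sec:reduction}

Given $k\ge1$ and a space $E$, let $H$ be the space of families
$(a_\alpha)_{|\alpha|=k}$ in $E$. For $\phi:\R^n\to E$ write
$\nabla^k\phi=(\partial^\alpha\phi)_{|\alpha|=k}$. Every element of $H$ is
$\nabla^kP$ for a polynomial $P$.

In Section~\ref{sec:scales} we define a number $[v]>0$ for each nonzero test
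field $v$, and prove that
\begin{equation}\label{eq:gauge-bound}
 [v]\lesssim\norm v_Z
\end{equation}
for every norm $Z$ in Theorem~\ref{thm:general}. The next statement is proved
in Section~\ref{sec:iteration}.

\begin{theorem}[Gradients with prescribed zeros]\label{thm:gradient}
There is $C_*=C_*(n,k)$ with the following property. Let
$v\in C_c^\infty(\R^n;V)$ be nonzero, and let $\Theta:V\to H$ be
$1$-Lipschitz and zero near the origin. Then there is
$\phi\in C_c^\infty(\R^n;E)$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $|\nabla^k\phi-\Theta(v)|\le C_*[v]$ on $\R^n$;
\item $\nabla^k\phi(x)=0$ whenever $\Theta$ vanishes on the ball
$B(v(x),C_*[v])\subset V$;
\item $\norm{\nabla^k\phi}_X\le C(n,k,X)\norm v_X$ for every $X$ in
Theorem~\ref{thm:general}.
\end{enumerate}
\end{theorem}

To apply it we need a potential for $L$. The following construction is that of
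Rai\c t\u a \cite{Ra19}, used here only at points of maximal rank.

\begin{lemma}[Surjective potential]\label{lem:potential}
If \eqref{eq:span} holds, there are $k\ge1$, a space $E$, and linear maps
$\pi:H\to V$ and $\tau:V\to H$ such that $\pi\tau=\operatorname{Id}$,
$\norm\tau\le1$, and $L(\pi\nabla^k\phi)=0$ for all smooth $\phi$.
\end{lemma}

\begin{proof}
Let $\varrho\ge1$ be the maximal rank of $L(\xi)$, and put
$G(\xi)=L(\xi)^*L(\xi)$. Write
\[
 \det(t-G(\xi))=t^{\dim V-\varrho}q(t,\xi),\qquad
 \Gamma(\xi)=q(G(\xi),\xi).
\]
The coefficient of $t^{\varrho-i}$ in $q$ is a homogeneous polynomial of degree
$2mi$. Hence $\Gamma(\xi)=\sum_{|\alpha|=k}\Gamma_\alpha\xi^\alpha$ with
$k=2m\varrho$. For $\xi\in\cO_L$, the polynomial $q(\cdot,\xi)$ vanishes at the
nonzero eigenvalues of the symmetric matrix $G(\xi)$ and does not vanish at
$0$. The image of $\Gamma(\xi)$ is therefore $\ker L(\xi)$. By density,
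$L(\xi)\Gamma(\xi)=0$ for all $\xi$.

Take $E=V$ and $\pi a=\sum\Gamma_\alpha a_\alpha$. Then
$L(\pi\nabla^k\phi)=0$, and $\pi$ is onto by \eqref{eq:span}. After multiplying
$\pi$ by a large constant, it has a right inverse of norm at most one.
\end{proof}

\begin{proof}[Proof of \eqref{eq:general-support} and
\eqref{eq:general-bounds}]
Assume $v\ne0$. Let $T$ be the nearest-point projection onto the closed convex
set $\cK+B(0,2C_*[v])$. The map $\operatorname{Id}-T$ is $1$-Lipschitz, so
Theorem~\ref{thm:gradient} applies to $\Theta=\tau\circ(\operatorname{Id}-T)$.
Set
\[
 u=v-\pi\nabla^k\phi.
\]
Then $Lu=Lv$, and (ii) gives
\begin{equation}\label{eq:margin}
 \nabla^k\phi=0\quad\text{on }\{x:\dist(v(x),\cK)<C_*[v]\}.
\end{equation}
This set is open and contains $\{v\in\cK\}$, which proves
\eqref{eq:general-support}. Since
$u-T(v)=\pi(\Theta(v)-\nabla^k\phi)$, property (i) yields
$\dist(u,\cK)\le(2+\norm\pi)C_*[v]$. Now \eqref{eq:gauge-bound} and (iii) give
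\eqref{eq:general-bounds}.
\end{proof}

For forms of degree at least two, the correction even has a primitive with the
same support property.

\begin{proposition}[Exact correction]\label{prop:exact}
Let $L=d$ on $\ell$-forms, $2\le\ell\le n-1$. In Theorem~\ref{thm:general} one
can arrange that $v-u=d\psi$, where $\psi$ is smooth and has compact support
in $\{v\notin\cK\}$.
\end{proposition}

\begin{proof}
Let $\iota$ denote contraction. In the preceding proof take $k=1$,
$E=\Lambda^{\ell-1}$, $\pi a=\sum_idx_i\wedge a_i$, and
$\tau b=\ell^{-1}(\iota_{e_i}b)_i$. These have the properties listed in
Lemma~\ref{lem:potential}, and $v-u=d\phi$. Put
\[
 \psi=\phi-\frac1{\ell-1}\,d(\iota_x\phi).
\]
Then $d\psi=d\phi$. A constant $(\ell-1)$-form $a$ satisfies
$d(\iota_xa)=(\ell-1)a$. Since $\phi$ is locally constant on the open set in
\eqref{eq:margin}, $\psi$ vanishes there.
\end{proof}

\section{Heavy and light scales}\label{sec:scales}

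Let $\mu$ be a nonzero finite positive Borel measure on $\R^n$, of total mass
$\norm\mu$, and put $m_j(x)=\mu(B(x,r_j))$. The scale $j$ is \emph{heavy at
$x$} if
\[
 m_{j+1}(x)>\tfrac12m_j(x),
\]
and \emph{light at $x$} otherwise. Let $\cL_\mu(x)$ be the set of light scales.

\subsection{Separation of heavy points}

\begin{lemma}[Correction balls]\label{lem:balls}
For each $j$ there is a locally finite family $\cB_j$ of disjoint balls of
radius $6r_{j+1}$ such that, for every $x\in\R^n$:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item at most one $B\in\cB_j$ meets $B(x,r_{j+1})$, and such a ball satisfies
$B\subset B(x,13r_{j+1})\subset B(x,r_j)$;
\item if $j$ is heavy at $x$, then $B(x,r_{j+1})\subset\frac12B$ for some
$B\in\cB_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=r_{j+1}$. Suppose that $2r<|x-x'|\le15r$ and, without loss of
generality, $m_{j+1}(x)\le m_{j+1}(x')$. The balls $B(x,r)$ and $B(x',r)$ are
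disjoint and lie in $B(x,16r)$. Thus $m_j(x)\ge2m_{j+1}(x)$, and $j$ is light
at $x$. So the distance between two heavy points is either at most $2r$ or
larger than $15r$.

Choose a maximal set of heavy points with mutual distances larger than $2r$,
and let $\cB_j$ consist of the balls of radius $6r$ around them. The centers
are more than $15r$ apart, whereas the center of a ball meeting $B(x,r)$ is
within $7r$ of $x$. This gives (a). By maximality every heavy point is within
$2r$ of a center, which gives (b).
\end{proof}

\subsection{Summation over light scales}
For $v\in C_c^\infty(\R^n;V)$ define
\begin{equation}\label{eq:gauge}
 [v]=\sup_j\norm{h_j}_{L^\infty}
 +\inf_\mu\ \sup_{x\in\R^n}\sum_{j\in\cL_\mu(x)}h_j^*(x).
\end{equation}
The first term is positive unless $v=0$.

\begin{proposition}[Critical norms control light scales]\label{prop:gauge}
Estimate \eqref{eq:gauge-bound} holds for every norm $Z$ in
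Theorem~\ref{thm:general}.
\end{proposition}

\begin{proof}
Assume $v\ne0$. For any $\mu$ and $x$ we have $m_j(x)\to\norm\mu>0$ as
$j\to-\infty$. Thus $\cL_\mu(x)$ is bounded below and can be listed as
$j_1<j_2<\cdots$. For $i\ge0$, at least $a-1-i$ light scales are smaller than
$j_a-i$. The mass is at least halved at each of them, so
\begin{equation}\label{eq:halving}
 m_{j_a-i}(x)\le2^{-(a-1-i)_+}\norm\mu.
\end{equation}

\emph{Besov and Triebel--Lizorkin norms.}
By the Sobolev embeddings \cite{Ja77}, every listed norm other than
$\norm\cdot_{Y_1}$ dominates the norm of $\dot B^{n/P}_{P,P}$ for some
$P\in(1,\infty)$. Take
\[
 d\mu=\sum_jr_j^{-n}(\cM_{1/2}h_j)^P\,dx,\qquad\text{so that}\qquad
 \norm\mu\lesssim\norm v_{\dot B^{n/P}_{P,P}}^P.
\]
By \eqref{eq:peetre}, $h_j^*(x)\lesssim\cM_{1/2}h_j(y)$ for all
$y\in B(x,r_j)$. Averaging the $P$th power in $y$ gives
$h_j^*(x)\lesssim m_j(x)^{1/P}$. This bounds the first term of
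\eqref{eq:gauge}. For the second, \eqref{eq:halving} with $i=0$ gives
\[
 \sum_ah_{j_a}^*(x)\lesssim\sum_{a\ge1}2^{-(a-1)/P}\norm\mu^{1/P}
 \lesssim\norm v_{\dot B^{n/P}_{P,P}}.
\]

\emph{The norm $Y_1$.}
Let $\nu=|D|^nv$ and $d\mu=|\nu|\,dx$. We have
$\Delta_jv=\kappa(\cdot/r_j)*\nu$ for a fixed Schwartz function $\kappa$.
Consequently
\[
 h_j^*(x)\lesssim\int\Bigl(1+\frac{|x-y|}{r_j}\Bigr)^{-1}d\mu(y)
 \lesssim\sum_{i\ge0}16^{-i}m_{j-i}(x).
\]
In particular $h_j\lesssim\norm\mu$. By \eqref{eq:halving},
\[
 \sum_ah_{j_a}^*(x)\lesssim\sum_{i\ge0}16^{-i}(i+2)\norm\mu
 \lesssim\norm v_{Y_1}.\qedhere
\]
\end{proof}

\section{The correction scheme}\label{sec:iteration}

This section proves Theorem~\ref{thm:gradient}.

\subsection{A cutoff without loss of derivatives}
For a smooth function $g$ and a ball $B$ of radius $r$, set
\begin{equation}\label{eq:ball-norm}
 \norm g_B=\sum_{\gamma}\frac{r^{|\gamma|}}{(\gamma!)^2}
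 \sup_B|\partial^\gamma g|\in[0,\infty],
\end{equation}
where $\gamma$ runs over all multi-indices. A constant $a$ has
$\norm a_B=|a|$. Leibniz's rule gives $\norm{fg}_B\le\norm f_B\norm g_B$ for
scalar $f$. We also have $\norm g_{B'}\le\norm g_B$ in each of two situations:
when $B'\subset B$, and when $\supp g\subset B$ and the radius of $B'$ is at
most $r$.

\begin{lemma}[Cutoff of a potential]\label{lem:cut}
There is $C_0=C_0(n,k)$ such that, for every ball $B$ and
$\psi\in C^\infty(\R^n;E)$, there is a smooth function $\Cut_B\psi$ supported
in $B$ with
\[
 \nabla^k\Cut_B\psi=\nabla^k\psi\quad\text{on }\tfrac12B,\qquad
 \norm{\nabla^k\Cut_B\psi}_B\le C_0\norm{\nabla^k\psi}_B.
\]
In particular, $\Cut_B\psi=0$ if $\nabla^k\psi=0$ on $B$.
\end{lemma}

\begin{proof}
By translation and scaling, let $B=B(0,1)$. Choose $\chi$ supported in $B$,
equal to $1$ on $\frac12B$, with
$|\partial^\gamma\chi|\le C^{|\gamma|+1}(\gamma!)^{3/2}$; see
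\cite[Theorem~1.4.2]{Ho83}. Then $\norm{\partial^\beta\chi}_B<\infty$ for every
$\beta$. Let $\widetilde\psi$ be $\psi$ minus its Taylor polynomial of degree
$k-1$ at $0$, and put $\Cut_B\psi=\chi\widetilde\psi$. By Leibniz's rule it
suffices to prove
\[
 \norm{\partial^\beta\widetilde\psi}_B\lesssim\norm{\nabla^k\psi}_B,
 \qquad|\beta|\le k.
\]
Consider the term of index $\gamma$ in \eqref{eq:ball-norm}. The finitely many
terms with $|\beta+\gamma|<k$ are bounded by $C\sup_B|\nabla^k\psi|$, by
Taylor's formula. For the others choose $\gamma'\le\gamma$ with
$|\gamma-\gamma'|=k-|\beta|$. Then
$|\partial^{\beta+\gamma}\widetilde\psi|\le|\partial^{\gamma'}\nabla^k\psi|$
and $\gamma'!\le\gamma!$. Each $\gamma'$ arises from at most $n^k$ indices
$\gamma$, and the estimate follows.
\end{proof}

\subsection{Definition of the iteration}
Fix $v$ and $\Theta$ as in Theorem~\ref{thm:gradient}. Since the first term in
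\eqref{eq:gauge} is positive, we can fix $\mu$ for which all the sums over
light scales are at most $[v]$. Let $\cB_j$ be given by Lemma~\ref{lem:balls}.
Bernstein's inequality gives
$\norm{\nabla v_j}_{L^\infty}\lesssim\sum_{i<j}r_i^{-1}[v]
\lesssim r_j^{-1}[v]$. Hence, with $M=C(n)[v]$, we have for all $x$ and $j$
\begin{equation}\label{eq:M}
 h_j(x)\le M,\qquad
 \sum_{i\in\cL_\mu(x)}h_i^*(x)\le M,\qquad
 \sup_{B(x,r_j)}|v_j-v_j(x)|\le M.
\end{equation}
The target at scale $j$ is $w_j=\Theta(v_j)$. As $\Theta$ is $1$-Lipschitz,
\begin{equation}\label{eq:target}
 |w_{j+1}-w_j|\le h_j,\qquad
 \omega_j(x):=\sup_{B(x,r_j)}|w_j-w_j(x)|\le M.
\end{equation}

Choose $j_0$ so negative that $w_{j_0}=0$, and set $\phi_{j_0}=0$. Suppose that
a smooth $\phi_j$ has been defined, and write
\[
 z_j=\nabla^k\phi_j,\qquad e_j(x)=\norm{z_j-w_j(x)}_{B(x,r_j)}.
\]
Here $w_j(x)$ is regarded as a constant function. For $B\in\cB_j$ with center
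$y$, choose a polynomial $P_B$ with $\nabla^kP_B=w_j(y)$, and put
\begin{equation}\label{eq:fraction}
 \sigma_B=\norm{z_j-w_j(y)}_B,\qquad
 t_B=\min\Bigl\{1,\frac{2\sup_Bh_j}{\sigma_B}\Bigr\},
\end{equation}
with $t_B=1$ if $\sigma_B=0$. Define
\begin{equation}\label{eq:iteration}
 \phi_{j+1}=\phi_j-\sum_{B\in\cB_j}t_B\,\Cut_B(\phi_j-P_B).
\end{equation}
Note that $\sigma_B\le e_j(y)$. These quantities are finite by induction,
starting from $e_{j_0}=0$ and using \eqref{eq:any-step} below. By
Lemma~\ref{lem:cut},
\begin{equation}\label{eq:bump}
 z_{j+1}-z_j=\sum_{B\in\cB_j}\zeta_B,\qquad
 \supp\zeta_B\subset B,\qquad
 \norm{\zeta_B}_B\le2C_0\sup_Bh_j,
\end{equation}
and $\zeta_B=-t_B(z_j-w_j(y))$ on $\frac12B$.

\begin{lemma}[One step]\label{lem:step}
Let $C_1=2C_0+1$. For all $x$ and $j\ge j_0$,
\begin{equation}\label{eq:any-step}
 e_{j+1}(x)\le e_j(x)+C_1h_j^*(x).
\end{equation}
If $j$ is heavy at $x$, then
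\begin{equation}\label{eq:heavy-step}
 e_{j+1}(x)\le\max\{3\omega_j(x),\,e_j(x)-h_j(x)\}+|w_{j+1}(x)-w_j(x)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $B'=B(x,r_{j+1})$ and $\widetilde e=\norm{z_{j+1}-w_j(x)}_{B'}$. Then
\[
 e_{j+1}(x)\le\widetilde e+|w_{j+1}(x)-w_j(x)|.
\]
At most one $B\in\cB_j$ meets $B'$, and $\sup_Bh_j\le h_j^*(x)$ for that ball.
So \eqref{eq:bump} gives $\widetilde e\le e_j(x)+2C_0h_j^*(x)$. Together with
\eqref{eq:target}, this proves \eqref{eq:any-step}.

Suppose that $j$ is heavy at $x$. There is $B\in\cB_j$, with center $y$, such
that $B'\subset\frac12B$ and $B\subset B(x,r_j)$. Abbreviate $t=t_B$,
$e=e_j(x)$ and $\omega=\omega_j(x)$. On $B'$,
\[
 z_{j+1}-w_j(x)=(1-t)\bigl(z_j-w_j(x)\bigr)+t\bigl(w_j(y)-w_j(x)\bigr).
\]
Hence $\widetilde e\le(1-t)e+t\omega$. If $t=1$ or $e\le3\omega$, this is at
most $3\omega$. Otherwise, since $\sigma_B\le e+\omega$ and $x\in B$,
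\eqref{eq:fraction} gives $t\ge2h_j(x)/(e+\omega)$. Using $e>3\omega$, we get
\[
 \widetilde e\le e-2h_j(x)\frac{e-\omega}{e+\omega}\le e-h_j(x).\qedhere
\]
\end{proof}

\subsection{Boundedness and extinction of the error}

\begin{lemma}[Uniform error bound]\label{lem:uniform}
For all $x$ and $j\ge j_0$ we have $e_j(x)\le(C_1+4)M$.
\end{lemma}

\begin{proof}
At a heavy scale, \eqref{eq:heavy-step}, \eqref{eq:M} and \eqref{eq:target}
give $e_{j+1}(x)\le\max\{4M,e_j(x)\}$. Thus $\max\{4M,e_j(x)\}$ starts at $4M$
and does not increase at heavy scales. By \eqref{eq:any-step} and
\eqref{eq:M}, its total increase over the light scales is at most $C_1M$.
\end{proof}

The next lemma produces the exact coincidence set.

\begin{lemma}[Extinction]\label{lem:extinction}
Let $C_2=2C_1+7$. If $\Theta$ vanishes on $B(v(x),C_2M)$, then $z_j(x)=0$ for
all large $j$.
\end{lemma}

\begin{proof}
Let $J\ge j_0$ be the least integer such that
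\[
 |v_j(x)-v(x)|\le(C_2-1)M\qquad\text{for all }j\ge J.
\]
By \eqref{eq:M} and the hypothesis on $\Theta$,
\begin{equation}\label{eq:zero-target}
 w_j=0\quad\text{on }B(x,r_j),\qquad j\ge J.
\end{equation}

Suppose that $e_j(x)=0$ for some $j\ge J$. Then $z_j=0$ on $B(x,r_j)$. A ball
$B\in\cB_j$ meeting $B(x,r_{j+1})$ lies in $B(x,r_j)$, so it has $\sigma_B=0$
and $\zeta_B=0$. Hence $e_{j+1}(x)=0$. It therefore suffices to find one
$j\ge J$ with $e_j(x)=0$.

If $J=j_0$, take $j=j_0$. If $J>j_0$, minimality gives
$|v_{J-1}(x)-v(x)|>(C_2-1)M$. Since $h_{J-1}\le M$,
\[
 \sum_{j\ge J}h_j(x)\ge|v_J(x)-v(x)|>(C_2-2)M.
\]
The light scales contribute at most $M$, so
\begin{equation}\label{eq:descent}
 \sum_{j\ge J,\ j\notin\cL_\mu(x)}h_j(x)>(2C_1+4)M.
\end{equation}
Assume that $e_j(x)>0$ for all $j\ge J$. By \eqref{eq:zero-target},
inequality \eqref{eq:heavy-step} then reads $e_{j+1}(x)\le e_j(x)-h_j(x)$ at
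every heavy scale $j\ge J$. Use \eqref{eq:any-step} at the light scales and
Lemma~\ref{lem:uniform} at scale $J$. For every $i>J$ this gives
\[
 0<e_i(x)\le(C_1+4)M+C_1M-\sum_{J\le j<i,\ j\notin\cL_\mu(x)}h_j(x),
\]
which contradicts \eqref{eq:descent} for large $i$.
\end{proof}

\subsection{Completion of the gradient theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
Put $\zeta_j=z_{j+1}-z_j$. By \eqref{eq:bump} and
Lemma~\ref{lem:balls}(a),
\begin{equation}\label{eq:increments}
 |\partial^\gamma\zeta_j(x)|\le C_\gamma r_j^{-|\gamma|}h_j^*(x)
 \qquad\text{for all }\gamma.
\end{equation}

\emph{Convergence and support.}
Uniformly in $j$ we have
$|v_j(x)|\lesssim\norm v_{L^1}\dist(x,\supp v)^{-n}$. So all the $w_j$ are
supported in one ball $B(0,R)$. A ball contributes to \eqref{eq:iteration} only
if it meets $B(0,R)$ or $\supp\phi_j$, and its diameter is less than $r_j$. By
induction, all the $\phi_j$ are supported in $B(0,R+\sum_{i\ge j_0}r_i)$.
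By \eqref{eq:increments} and the rapid decay of $\norm{h_j}_{L^\infty}$, all
derivatives of $\phi_j$ of order at least $k$ converge uniformly. The common
compact support gives the same for lower orders. Let $\phi\in C_c^\infty$ be
the limit. Since $w_j\to\Theta(v)$, Lemmas~\ref{lem:uniform}
and~\ref{lem:extinction} give (i) and (ii) with $C_*[v]=C_2M$.

\emph{Regularity.}
Let $s>0$ be the smoothness index of $X$. Choose $\theta<1$ with
$n(1/\theta-1)<s$ and an even integer $N>s$. Put $g_j=\cM_\theta h_j$, and
note that $g_j\le\cM_\theta g_j$ almost everywhere.

For $i\ge j$, the function $\Delta_i\zeta_j$ is the convolution of
$r_i^N|D|^N\zeta_j$ with an $L^1$-normalized Schwartz kernel at scale $r_i$.
Since $|D|^N$ is a differential operator, \eqref{eq:increments} and
\eqref{eq:peetre} give
\[
 |\Delta_i\zeta_j|\lesssim(r_i/r_j)^Ng_j.
\]
For $i<j$, two applications of \eqref{eq:peetre} give
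\[
 |\zeta_j(y)|\lesssim h_j^*(y)\lesssim
 g_j(y)^\theta g_j(x)^{1-\theta}
 \Bigl(1+\frac{|x-y|}{r_j}\Bigr)^{n(1/\theta-1)}.
\]
Integrating against the absolute value of the kernel of $\Delta_i$, we obtain
\[
 |\Delta_i\zeta_j|\lesssim(r_i/r_j)^{n(1/\theta-1)}
 g_j^{1-\theta}\cM(g_j^\theta)
 \le(r_i/r_j)^{n(1/\theta-1)}\cM_\theta g_j.
\]
With $\delta=\min\{N-s,\,s-n(1/\theta-1)\}>0$, the two cases combine to
\[
 r_i^{-s}|\Delta_i\nabla^k\phi|
 \lesssim\sum_j16^{-\delta|i-j|}\,\cM_\theta\cM_\theta(r_j^{-s}h_j).
\]
Take the norm in $\ell^q(L^p)$ or $L^p(\ell^q)$. Young's inequality in the
scale index and the boundedness of $\cM_\theta$ prove (iii).
\end{proof}

\section{Closure in the critical space}\label{sec:closure}

The assertions \eqref{eq:general-support} and \eqref{eq:general-bounds} are now
established. The map $v\mapsto u$ is nonlinear, so the passage to Sobolev data
needs a short argument. We give it for any $L$ satisfying \eqref{eq:span}.

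\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $v$ is constant, let $u$ be its nearest point in $B(0,\lambda)$ for (a), and
let $u=0$ for (b). Assume from now on that $\norm v_{Y_p}>0$.

(a) By Lemma~\ref{lem:capacity}, there are $v^{(i)}\in C_c^\infty$ converging
to $v$ in $Y_p$ and almost everywhere, with
$\norm{v^{(i)}}_{Y_p}\le2\norm v_{Y_p}$. Apply the smooth result to $v^{(i)}$
with $\cK=B(0,\lambda+\norm v_{Y_p})$. The resulting fields satisfy
\[
 Lu^{(i)}=Lv^{(i)},\qquad
 \norm{u^{(i)}}_{L^\infty}\le\lambda+C\norm v_{Y_p},\qquad
 \norm{u^{(i)}}_{Y_p}\le C\norm v_{Y_p}.
\]
Along a subsequence, $u^{(i)}$ converges weak-$*$ in $L^\infty$ to some $u$,
and $|D|^{n/p}u^{(i)}$ converges weakly in $L^p$. Testing against Schwartz
functions with spectrum away from $0$ identifies the second limit as
$|D|^{n/p}u$. So $u$ satisfies the same two bounds, and $Lu=Lv$. For almost
every $x$ with $|v(x)|\le\lambda$ we have $v^{(i)}(x)\in\cK$, and hence
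$u^{(i)}(x)=v^{(i)}(x)$, for all large $i$. Dominated convergence shows that
$u=v$ almost everywhere on this set.

(b) Write $v=\sum_iv^{(i)}$ in $Y_p$, with $v^{(i)}\in C_c^\infty(\Omega;V)$
and $\sum_i\norm{v^{(i)}}_{Y_p}\le3\norm v_{Y_p}$. The smooth result with
$\cK=\{0\}$ gives $u^{(i)}\in C_c^\infty(\Omega;V)$ with $Lu^{(i)}=Lv^{(i)}$
and
\[
 \norm{u^{(i)}}_{L^\infty}+\norm{u^{(i)}}_{Y_p}\le C\norm{v^{(i)}}_{Y_p}.
\]
The series $u=\sum_iu^{(i)}$ converges both uniformly and in $Y_p$, and its sum
has the required properties.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:general}]
Only the converse remains. If \eqref{eq:span} fails, there is a unit vector $a$
orthogonal to $\ker L(\xi)$ for all $\xi\in\cO_L$. Let $\Omega$ be the given
bounded open set, let $g\in C_c^\infty(\Omega)$, and let $u$ be the
representative of $v=ga$. The field $z=v-u$ has compact support and
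$L(\xi)\widehat z(\xi)=0$. Hence $a\cdot\widehat z=0$ almost everywhere, and
$a\cdot u=g$. Thus $\norm g_{L^\infty}\le C\norm g_{Y_p}$ on
$C_c^\infty(\Omega)$. After a translation and a dilation, this contradicts
Lemma~\ref{lem:capacity}.
\end{proof}

For $p=n$ the bounds can be localized to the set where $v$ is large. Let
$T_\lambda$ be the nearest-point projection onto $B(0,\lambda)$. Apply
Theorem~\ref{thm:main}(a), at level zero, to $v-T_\lambda(v)$, and add
$T_\lambda(v)$ to the result. This gives $u$ with $Lu=Lv$, $u=v$ a.e.\ on
$\{|v|\le\lambda\}$, and
\[
 \norm{u-T_\lambda(v)}_{L^\infty}+\norm{\nabla(u-v)}_{L^n}
 \le C\norm{\nabla v}_{L^n(\{|v|>\lambda\})}.
\]

\section{Duality and estimates up to the boundary}\label{sec:duality}

For a distribution $f$ on an open set $\Omega$ and $1\le p<\infty$, put
\[
 \norm f_{Y_p'(\Omega)}
 =\sup\{|\pair fv|:v\in C_c^\infty(\Omega;V),\ \norm v_{Y_p}\le1\}.
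\]
For $p>1$ this is the norm of $\dot W^{-n/p,p'}(\Omega)$. In the next theorem
nothing is assumed about $\partial\Omega$ or about the behavior of $w$ near it.

\begin{theorem}[Endpoint estimates on open sets]\label{thm:dual}
Assume \eqref{eq:span}. Let $\Omega\subset\R^n$ be open, and let $f=L^*w$ for
some $W$-valued distribution $w$ on $\Omega$. If $f\in L^1(\Omega;V)$, then
\begin{equation}\label{eq:dual}
 \norm f_{Y_p'(\Omega)}\le C(L,p)\norm f_{L^1(\Omega)},\qquad1\le p<\infty.
\end{equation}
For $1<p<\infty$ and every decomposition $f=f_0+f_1$ with $f_1\in L^1(\Omega;V)$,
\begin{equation}\label{eq:dual-strong}
 \norm f_{Y_p'(\Omega)}
 \le C(L,p)\bigl(\norm{f_0}_{Y_p'(\Omega)}+\norm{f_1}_{L^1(\Omega)}\bigr).
\end{equation}
For $\ell$-forms with $2\le\ell\le n-1$, both estimates hold under the weaker
hypothesis that $d^*f=0$ in $\Omega$.
\end{theorem}

\begin{proof}
Given $v\in C_c^\infty(\Omega;V)$, take $u$ from Theorem~\ref{thm:general} with
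$\cK=\{0\}$. Then $u\in C_c^\infty(\Omega;V)$ and
$\pair fv=\pair w{Lv}=\pair fu$. Both estimates follow from
\eqref{eq:general-bounds}. If $\ell\ge2$ and $d^*f=0$, use
Proposition~\ref{prop:exact} instead: $v-u=d\psi$ with
$\psi\in C_c^\infty(\Omega;\Lambda^{\ell-1})$, so again $\pair fv=\pair fu$.
\end{proof}

Bourgain, Brezis and Mironescu \cite{BBM04} bounded the circulation of a
$\dot W^{1,n}$ field along a closed curve. For surfaces of dimension at least
two, closedness can be dropped.

\begin{corollary}[Surfaces with boundary]\label{cor:surface}
Let $2\le\ell\le n-1$ and $1\le p<\infty$. For every smooth compact oriented
$\ell$-dimensional submanifold $\Sigma\subset\R^n$ with nonempty boundary, and
every $v\in C_c^\infty(\R^n;\Lambda^\ell)$,
\[
 \Bigl|\int_\Sigma v\Bigr|\le\mathcal H^\ell(\Sigma)
 \Bigl(\max_{\partial\Sigma}|v|+C(n,\ell,p)\norm v_{Y_p}\Bigr).
\]
\end{corollary}

\begin{proof}
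Apply Proposition~\ref{prop:exact} with
$\cK=B(0,\max_{\partial\Sigma}|v|)$. Since $\psi=0$ on $\partial\Sigma$,
Stokes' theorem gives $\int_\Sigma v=\int_\Sigma u$. Now use
\eqref{eq:general-bounds}.
\end{proof}

The restriction $\ell\ge2$ is necessary here, and therefore also in
Proposition~\ref{prop:exact}. Let $p>1$ and let $\Sigma$ be the segment
$[0,e_1]$. By Lemma~\ref{lem:capacity} and dilation, there are cutoffs
$g_0,g_\infty$ with arbitrarily small seminorms such that $g_0=1$ near $0$,
$\supp g_0\subset B(0,1/3)$, and $g_\infty=1$ on $B(0,2)$. The form
$v=(g_\infty-g_0-g_0(\cdot-e_1))\,dx_1$ vanishes on $\partial\Sigma$, while
$\int_\Sigma v\ge1/3$.

\section{Two consequences}\label{sec:consequences}

On smooth planar domains, Brezis and Van Schaftingen \cite{BVS07} estimated
the solution of the Dirichlet problem with divergence-free $L^1$ data. For data
that have a potential, such as $f=\nabla w$ or $f=\nabla^\perp w$, the estimate
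holds with a constant independent of the domain.

\begin{corollary}[Planar Dirichlet problem]\label{cor:planar}
Let $n=2$ and assume \eqref{eq:span}. Let $\Omega\subset\R^2$ be any bounded
open set, and let $f=L^*w\in L^1(\Omega;V)$ for a distribution $w$ on $\Omega$.
Then $-\Delta U=f$ has a unique solution $U\in H^1_0(\Omega;V)$, and
\[
 \norm U_{L^\infty}+\norm{\nabla U}_{L^2}\le C(L)\norm f_{L^1(\Omega)}.
\]
\end{corollary}

\begin{proof}
Here $\norm v_{Y_2}=\norm{\nabla v}_{L^2}$ and
$\norm v_{Y_1}=\norm{\Delta v}_{L^1}$. Existence, uniqueness and the energy
bound follow from \eqref{eq:dual} with $p=2$.

Fix a unit vector $a\in V$ and $0\le g\in C_c^\infty(\Omega)$. Exhaust $\Omega$
by increasing smooth open sets $\Omega_i\Subset\Omega$ containing $\supp g$.
Let $\eta_i\in H^1_0(\Omega_i)$ solve $-\Delta\eta_i=g$, and extend it by zero.
Since $\eta_i\ge0$, its Laplacian on $\R^2$ is $-g$ plus a positive measure on
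$\partial\Omega_i$ of mass $\int g$. Fine mollifications of $\eta_i$ therefore
belong to $C_c^\infty(\Omega)$ and have $Y_1$ seminorm at most
$2\norm g_{L^1}$. They converge to $\eta_i$ in $H^1$, so \eqref{eq:dual} with
$p=1$ gives
\[
 \Bigl|\int_\Omega\nabla(a\cdot U)\cdot\nabla\eta_i\Bigr|
 \le C\norm f_{L^1}\norm g_{L^1}.
\]
Let $\eta\in H^1_0(\Omega)$ solve $-\Delta\eta=g$. Then $\eta_i$ is the
orthogonal projection of $\eta$ onto $H^1_0(\Omega_i)$ for the Dirichlet inner
product, so $\eta_i\to\eta$ in $H_0^1(\Omega)$. The left side thus tends to
$|\int(a\cdot U)g|$, which proves the uniform bound.
\end{proof}

\begin{corollary}[The divergence on rough domains]\label{cor:div}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain. Suppose that every
$g\in L^n(\Omega)$ of mean zero is the divergence of some
$v\in W^{1,n}_0(\Omega;\R^n)$ with $\norm{\nabla v}_{L^n}\le A\norm g_{L^n}$.
Then every such $g$ is the divergence of some
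$u\in(W^{1,n}_0\cap C_0)(\Omega;\R^n)$ with
\[
 \norm u_{L^\infty}+\norm{\nabla u}_{L^n}\le C(n)A\norm g_{L^n}.
\]
Moreover, every $w\in W^{1,1}(\Omega)$, with mean value $w_\Omega$, satisfies
\[
 \norm{w-w_\Omega}_{L^{n/(n-1)}(\Omega)}\le C(n)A\norm{\nabla w}_{L^1(\Omega)}.
\]
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm:main}(b) with $\ell=n-1$ and $p=n$. The
field $u$ constructed there is a limit of test fields both uniformly and in
$W^{1,n}$. For bounded $w\in W^{1,1}(\Omega)$ it follows that
\[
 \Bigl|\int_\Omega wg\Bigr|=\Bigl|\int_\Omega\nabla w\cdot u\Bigr|
 \le C(n)A\norm{\nabla w}_{L^1}\norm g_{L^n}.
\]
Duality gives the second claim for such $w$. Truncation and Fatou's lemma give
it in general.
\end{proof}

The hypothesis holds on every John domain \cite{ADM06}, so the theorem of
\cite{BB03} on bounded solutions of $\Div u=g$ extends from Lipschitz domains
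to John domains.

\section*{Statement and declaration}
This manuscript was produced by an AI system, starting from \cite{DDSWY26}.
None of the proofs depends on the 2026 preprints cited below.

\end{document}
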